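\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\HH}{H\!H}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The formality threshold of Euclidean configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_r$ be the space of $r$ distinct ordered points in $\R^n$. P.~Salvatore showed that the cochain algebra of $X_r$ is formal over every ring if $r\leq n$, and he left the range $r>n$ open.

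We prove that for $n\geq 2$ the space $X_r$ is formal over $\Z$ if and only if $r\leq 2\lfloor n/2\rfloor+1$. Over a field of characteristic $p$ and for even $n\geq 4$, it is formal if and only if $r\leq (p-1)(n-2)+3$. For odd $n$ we determine the threshold exactly if $p=2$, and up to one value of $r$ otherwise. The main tool is a theorem saying that, in a range of degrees, Hochschild classes lift uniquely when points are added to a configuration.
\end{abstract}
\maketitle

\section{Introduction}
Let $n\geq 2$, and let $X_r$ denote the space of $r$-tuples of distinct points in $\R^n$. A space is \emph{formal} over a commutative ring if its singular cochain algebra is connected to its cohomology by quasi-isomorphisms of associative dg algebras. Over fields of characteristic zero every $X_r$ is formal, by work of M.~Kontsevich and of P.~Lambrechts and I.~Voli\'c \cite{LV}. For other coefficients, P.~Salvatore obtained the following result:

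\begin{theorem}\label{salvatore}\cite{Sal}
\begin{itemize}
\item[(i)] If $r\leq n$, then $X_r$ is formal over every commutative ring.
\item[(ii)] If $n=2$, then $X_3$ is formal over $\Z$, but $X_r$ is not formal over $\F_2$ for $r\geq 4$.
\end{itemize}
\end{theorem}

Salvatore asks what happens over the integers and in positive characteristic, and records the case $r>n$ as open. Further sufficient conditions for formality were found by J.~Cirici and G.~Horel \cite{CH} for even $n$, and by P.~Boavida de Brito and G.~Horel \cite{BH}, who prove formality over $\F_p$ for $n\geq 3$ and $r\leq p-1$. These results do not locate, in any dimension $n\geq3$, the number of points at which formality stops. That is the purpose of this paper.

\begin{theorem}\label{main}
Let $n\geq 3$, let $k$ be a field of characteristic $p>0$, and put
\[ r_0=(p-1)(n-2)+3. \]
\begin{itemize}
\item[(i)] The space $X_r$ is formal over $k$ if $r<r_0$, and it is not formal over $k$ if $r>r_0$.
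\item[(ii)] If $n$ is even, then $X_{r_0}$ is formal over $k$.
\item[(iii)] If $n$ is odd and $p=2$, then $X_{r_0}=X_{n+1}$ is not formal over $k$.
\end{itemize}
\end{theorem}

We do not decide the remaining case, in which $n$ and $p$ are both odd and $r=r_0$. Over the integers the answer is complete:

\begin{theorem}\label{integral}
For $n\geq 2$ the following are equivalent:
\begin{itemize}
\item[(i)] $X_r$ is formal over $\Z$.
\item[(ii)] $X_r$ is formal over $\F_2$.
\item[(iii)] $r\leq 2\lfloor n/2\rfloor+1$.
\end{itemize}
\end{theorem}

The strategy has a parallel in M.~Langer's study \cite{Lan} of the secondary multiplication in Tate cohomology. He shows that this Hochschild class can be non-zero although no module detects it, so that it pays to attack the class itself. For the quaternion group he does so by rigidity and symmetry. If the class were a coboundary $\delta g$, then the relations of the cohomology ring would force the value of $g(x,y)+g(y,x)$, and the forced value is not invariant under the exchange of $x$ and $y$.

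In our setting the part of $g$ is played by a Hochschild class which exists on a formal algebra: the derivation given by the grading (as in \cite{Kal}), or a central element. Rigidity is provided by Theorem~\ref{lifting}, which says that such a class lifts uniquely when points are added. The lift is therefore coherently invariant under permutations of the new points, and a computation on spheres shows that this is impossible. Theorem~\ref{lifting} may be viewed as an analogue, in higher cohomological degrees, of Y.~Ihara's stability theorem for derivations of braid Lie algebras \cite{Iha}.

The remainder of this section collects standard material. In the second section we prove the lifting theorem, and in the third section we apply it. Theorem~\ref{main} is the combination of Theorems~\ref{few}, \ref{critical}, \ref{many} and~\ref{oddtwo}. Theorem~\ref{integral} is deduced at the end.

\subsection{Notations and conventions}
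From now on $n\geq 3$ and $S=S^{n-1}$. Coefficients lie in a field $k$, except that $k=\Z$ is also allowed in the rest of this section and in Theorem~\ref{critical}. The shift $[m]$ raises homological degrees by $m$. Tensor products and commutators follow the Koszul sign rule.

A \emph{local system} on a space $Y$ is a functor from the fundamental $\infty$-groupoid of $Y$ to the derived $\infty$-category of $k$. For connected $Y$ this amounts to a dg module over $C_*(\Omega Y)$. We write $C^*(Y;\cM)$ and $C_*(Y;\cM)$ for cochains and chains with coefficients in $\cM$. If $q$ is a fibre bundle, then $q_*\cM$ is the local system on the base formed by the cochains of the fibres.

\subsection{Configuration spaces and their loop spaces}\label{confs}
For a space $Y$ we put
\[ \Lambda^s(Y)=H^{s(n-1)}(Y),\qquad U_w(Y)=H_{w(n-2)}(\Omega Y), \]
and we call $w$ the \emph{weight}. The following facts are due to F.~Cohen, to Cohen and Gitler, and to Fadell and Husseini; see \cite{CG} and \cite{Sal}, \S\S 2--3.

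The direction from the point $a$ to the point $b$ defines the \emph{Gauss map} $X_r\to S$, and $\omega_{ab}$ denotes the pullback of the fundamental class. These classes generate $\Lambda=H^*(X_r)$, subject to
\[ \omega_{ba}=(-1)^n\omega_{ab},\qquad \omega_{ab}^2=0,\qquad
\omega_{ab}\omega_{bc}+\omega_{bc}\omega_{ca}+\omega_{ca}\omega_{ab}=0. \]
For any ordering of the labels, the products $\omega_{a_1b_1}\cdots\omega_{a_sb_s}$ with $a_i<b_i$ and $b_1<\dots<b_s$ form a basis. In particular $\Lambda^s=0$ for $s\geq r$. The algebra $\Lambda$ is Koszul, and its Koszul dual is $U=H_*(\Omega X_r)$, generated by the basis $t_{ab}\in U_1$ dual to the $\omega_{ab}$. If $n$ is even or $k$ has characteristic $2$, the relations of $U$ read
\[ t_{ab}=t_{ba},\qquad [t_{ab},t_{ac}+t_{bc}]=0,\qquad [t_{ab},t_{cd}]=0 \]
for distinct $a,b,c,d$. In these two cases the element
\[ z_r=\sum_{a<b}t_{ab} \]
is central.

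\begin{proposition}\label{coformal}
The space $X_r$ is formal if and only if the dg algebra $C_*(\Omega X_r)$ is formal.
\end{proposition}
\begin{proof}
By the theorems of Adams and of Eilenberg and Moore (see \cite{FHT}), each of the dg algebras $C^*(X_r)$ and $C_*(\Omega X_r)$ is quasi-isomorphic to the dual of the bar construction of the other. By the Koszul property, the same holds for the pair $\Lambda$, $U$.
\end{proof}

\subsection{Hochschild cohomology}
Let $\cU_T$ be the local system on $T$ with stalk $C_*(\Omega_\tau T)$ at $\tau$. A map $f:Y\to T$ induces $f_*:\cU_Y\to f^*\cU_T$. If the spaces are connected, then the bimodule $C_*(\Omega Y)$ is induced from the trivial module along the diagonal of $\Omega Y$. This gives the familiar natural isomorphism
\begin{equation}\label{hh}
H^*(Y;f^*\cU_T)\cong \HH^*\bigl(C_*(\Omega Y),C_*(\Omega T)\bigr).
\end{equation}
Here the right hand side is graded by total degree. For the graded algebra $U$ we write $\HH^{l,*}(U)$ for the Hochschild classes with $l$ arguments. The Koszul resolution of $U$ has length $r-1$, so that
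\begin{equation}\label{dimension}
\HH^{l,*}(U)=0\quad\text{for } l\geq r.
\end{equation}

\subsection{The obstruction classes}\label{obstruction}
We recall the obstruction theory of \cite{Kad}. Choose a minimal $A_\infty$-structure on $U$ which models $C_*(\Omega X_r)$. The operation $m_l$ has homological degree $l-2$. Hence it vanishes unless $l=2+(n-2)j$ for some $j$, in which case it raises the weight by $j$, and we denote it by $m_{(j)}$.

Suppose that $m_{(i)}=0$ for $0<i<j$. Then $m_{(j)}$ is a Hochschild cocycle, with class
\[ \gamma_j\in \HH^{2+(n-2)j,*}(U). \]
If $\gamma_j=0$, then an $A_\infty$-isomorphism with a single higher component removes $m_{(j)}$ and leaves the earlier operations unchanged. Infinite compositions of these isomorphisms converge. Together with \eqref{dimension} and Proposition~\ref{coformal} this yields:

\begin{proposition}\label{criterion}
Suppose that in some minimal model we have $m_{(j)}=0$ for all $j>0$ with $2+(n-2)j\leq r-1$. Then $X_r$ is formal.
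\end{proposition}

\section{Lifting of Hochschild classes}
In this section $k$ is an arbitrary field.

\subsection{The leading term of a class}
\begin{definition}
A space is \emph{admissible} if it is obtained from a point by a finite tower of fibre bundles which have sections, and whose fibres are homotopy equivalent to finite wedges of $(n-1)$-spheres. A local system $\cM$ on such a space is \emph{pure} if the homology $M$ of its stalk is concentrated in degrees $w(n-2)$ with $w\geq 0$. The corresponding summands are denoted by $M_w$.
\end{definition}

The spaces $X_r$ are admissible. An admissible space $Y$ is $(n-2)$-connected, and its cohomology is $\Lambda(Y)$; all the Serre spectral sequences of the tower collapse for degree reasons. Because of the sections, $\Omega Y$ is a product of loop spaces of wedges of $(n-1)$-spheres, so $\cU_Y$ is pure.

A pure local system is naturally filtered by its connective covers $F^w\cM=\tau_{\geq w(n-2)}\cM$, and the layers are constant. Filter $C=C^*(Y;\cM)$ accordingly. The first page of the resulting spectral sequence is $\Lambda(Y)\otimes M$. Let $\omega_e$ and $t_e$ be dual bases of $\Lambda^1(Y)$ and $U_1(Y)$, and put
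\[ \eps_Y=\sum_e\omega_e\otimes t_e\in \Lambda^1(Y)\otimes U_1(Y). \]
Up to a universal sign, the first differential is given by the action of $\eps_Y$. Indeed, it is the cup product with a class in $H^{n-1}(Y;\operatorname{Hom}(M_w,M_{w+1}))$. By the Hurewicz theorem this class is determined by its restrictions to spheres, where it is described by the Wang sequence. We denote the cohomology of this complex at $\Lambda^s(Y)\otimes M$ by
\[ K^s(Y;\cM). \]
A fibre sequence of pure local systems which is short exact on homology yields a long exact sequence of these groups.

A class in $\Lambda^s\otimes M_w$ has \emph{excess} $j=w-s$, and its total cohomological degree $D$ satisfies
\begin{equation}\label{degrees}
s=D+(n-2)j,\qquad w=D+(n-1)j.
\end{equation}
We want to discard the classes of large excess. To do so we use Deligne's d\'ecalage
\[ (\operatorname{Dec}^iC)^D=\{c\in F^{i+D}C^D\mid dc\in F^{i+D+1}C^{D+1}\}. \]
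The cohomology of its $i$-th layer is the part of the second page on which $w-D=i$ (\cite{Del}, \S 1.3). Put
\[ C_{\leq j}=C/\operatorname{Dec}^{(n-1)j+1}C. \]
By \eqref{degrees}, this complex is a finite iterated extension of layers indexed by integers $i\leq j$, where the $i$-th layer has as its cohomology the part of $K^*(Y;\cM)$ of excess $i$.

If a finite group $G$ acts on $Y$ and $\cM$, we represent $C$ by a filtered complex of $kG$-modules and take hypercohomology:
\[ H^D_G(Y;\cM)_{\leq j}=H^D(G;C_{\leq j}). \]
D\'ecalage preserves filtered quasi-isomorphisms, so these groups are well-defined and natural in $Y$ and $\cM$. They receive a natural map from $H^D_G(Y;\cM)$, which is bijective if $M_w=0$ for $w>j$. We omit $G$ if it is trivial.

\begin{proposition}\label{comparison}
Let $\cM\to\cM'$ be an equivariant map of pure local systems which is bijective on $K^s$ for $s\leq m$ and injective on $K^{m+1}$. Then
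\[ H^D_G(Y;\cM)_{\leq j}\longrightarrow H^D_G(Y;\cM')_{\leq j} \]
is bijective whenever $D+(n-2)j\leq m$.
\end{proposition}
\begin{proof}
On the layer of excess $i\leq j$, the cone of the map has no cohomology in degrees $\leq m-(n-2)i$. Hence the cone of $C_{\leq j}\to C'_{\leq j}$ has no cohomology in degrees $\leq D$, and neither has its hypercohomology.
\end{proof}

Since weights are non-negative, \eqref{degrees} shows that $C_{\leq -1}$ has no cohomology in degrees $\leq 1$, and that $C_{\leq 0}$ has none in degrees $\leq 2-n$. Therefore $H^1(Y;\cM)_{\leq 0}$ and $H^{2-n}(Y;\cM)_{\leq 1}$ are the weight one parts of $K^1$ and $K^0$, respectively. The image of a class of degree $1$ or $2-n$ in the respective group will be called its \emph{leading term}. In degree $2-n$ it is simply the restriction to a point.

For $\cM=\cU_Y$ the first differential is the commutator with $\eps_Y$. We have $\eps_Y^2=0$, because left multiplication by $\eps_Y$ is the first differential for the local system of paths to a base point. So $\eps_Y$ defines a class in $K^1(Y;\cU_Y)$. For every map $f:Y\to T$ of admissible spaces,
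\begin{equation}\label{natural}
f_*\eps_Y=f^*\eps_T.
\end{equation}
For $Y=S$ the only term of total degree $1$ is $\Lambda^1\otimes U_1$, and it survives. Thus $H^1(S;\cU_S)$ and its truncations with $j\geq 0$ are one-dimensional, spanned by a class which we also call $\eps_S$.

\begin{proposition}\label{classes}
Suppose that $X_r$ is formal.
\begin{itemize}
\item[(i)] Some class in $H^1(X_r;\cU_{X_r})$ has leading term $\eps_{X_r}$.
\item[(ii)] Every central element of $U$ of weight one is the leading term of a class in $H^{2-n}(X_r;\cU_{X_r})$.
\end{itemize}
\end{proposition}
\begin{proof}
By Proposition~\ref{coformal} there is an equivalence $C_*(\Omega X_r)\simeq U$, and we may assume that it induces the identity on homology. Central elements are Hochschild cocycles, so (ii) follows from \eqref{hh}.

For (i), let $\kappa$ be the class of the derivation which multiplies $U_w$ by $w$. A map $f:S\to X_r$ induces a map $k[t]\simeq C_*(\Omega S)\to U$. As $k[t]$ is free, this map is homotopic to the weight preserving homomorphism $t\mapsto f_*t$. Hence $f^*\kappa=f_*\kappa_S$, where $\kappa_S$ is the class of the derivation $t\mapsto t$. That derivation is not inner, so $\kappa_S=\lambda\eps_S$ with $\lambda\neq 0$. Since spheres span $H_{n-1}(X_r)$, the class $\lambda^{-1}\kappa$ has leading term $\eps_{X_r}$.
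\end{proof}

\subsection{Computation for products of spheres}
Let $A$ be a finite set. The loop homology of $S^A$ is
\[ Q_A=\bigotimes_{a\in A}k[v_a],\qquad |v_a|=n-2. \]
The variables commute for even $n$, and distinct variables anticommute for odd $n$. In both cases $Q_A$ is a domain.

Given maps $g',g:Y\to S^A$, let $\cN(g',g)$ be the pure local system whose stalk at $y$ consists of the chains on the space of paths from $g'(y)$ to $g(y)$. Its first differential is the operator
\begin{equation}\label{aomoto}
\sum_{a\in A}\bigl(\omega'_a\otimes L_a-\omega_a\otimes R_a\bigr)\quad\text{on}\quad \Lambda(Y)\otimes Q_A.
\end{equation}
Here $\omega'_a$ and $\omega_a$ are the pullbacks of the $a$-th fundamental class along $g'$ and $g$, and $L_a$, $R_a$ denote left and right multiplication by $v_a$. The next statement is a non-resonance result of the kind known for Orlik--Solomon algebras \cite{Yuz}.

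\begin{proposition}\label{forest}
Let $P$ be $\{x\}$ or $\{x,x'\}$, and let $Y$ be the configuration space with labels $A\sqcup P$. Let $g$ be given by the Gauss maps from the points of $A$ to $x$. Define $g'$ in the same way using $x'$, and let $g'$ be constant if $P=\{x\}$. Then $K^s(Y;\cN(g',g))=0$ for $s<|A|$.
\end{proposition}
\begin{proof}
Order the labels so that $P$ comes first, and call $\omega_{ab}$ \emph{inner} if $a,b\in A$. Filter $\Lambda(Y)$ by the spans of the products with at most $m$ inner factors. Rewriting a product in terms of the basis of \S\ref{confs} does not increase the number of inner factors, and \eqref{aomoto} preserves the filtration.

The inner factors of a basis element form a forest $\Phi$ on $A$, in which every vertex has at most one smaller neighbour. The other factors are at most one of $\omega_{bx},\omega_{bx'}$ for the least vertex $b$ of each tree, and possibly $\omega_{xx'}$. In the associated graded complex we have
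\[ \omega_{ab}\omega_{ax}=\omega_{ab}\omega_{bx},\qquad \omega_{ab}\omega_{ax'}=\omega_{ab}\omega_{bx'}\qquad (a,b\in A). \]
So this complex is a direct sum indexed by the forests $\Phi$.

If $P$ has two elements, filter each summand further by the multiples of $\omega_{xx'}$; this makes $\omega_{bx}\omega_{bx'}$ zero. Every layer is then a tensor product, over the trees $B$ of $\Phi$, of two-term complexes
\[ Q_B\longrightarrow Q_B^{\,|P|}, \]
shifted upwards by at least the number of edges of $\Phi$. The first component of this map is, up to sign, right multiplication by $\sum_{a\in B}v_a$, which is injective. By the K\"unneth formula, cohomology can only occur if $s$ is at least the number of edges plus the number of trees. This sum is $|A|$.
\end{proof}

\begin{proposition}\label{fibre}
Let $Y$ be admissible, and let $q:E\to Y$ be a fibre bundle with a section whose fibre is homotopy equivalent to a finite wedge of $(n-1)$-spheres. Let $V$ be the $(n-1)$-st cohomology of the fibre. Suppose that $\cM$ is a pure local system on $E$ whose first differential $M\to V\otimes M$ on the fibre is injective, with cokernel $\bar M$. Then $q_*\cM[n-1]$ is pure with homology $\bar M$, and
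\[ K^s(Y;q_*\cM[n-1])\cong K^{s+1}(E;\cM). \]
\end{proposition}
\begin{proof}
The first claim is the Wang sequence of the fibre. The local system $q_*(F^w\cM)[n-1]$ is $w(n-2)$-connective, so it maps canonically to $F^w(q_*\cM[n-1])$. We obtain a map of spectral sequences. On the first page it is the chain map
\[ \Lambda(E)\otimes M\longrightarrow \Lambda(Y)\otimes V\otimes M\longrightarrow \Lambda(Y)\otimes\bar M \]
given by integration along the fibre and projection. Filter both sides by the degree in $\Lambda(Y)$. On the layers the map is a quasi-isomorphism, because $0\to M\to V\otimes M\to\bar M\to 0$ is exact.
\end{proof}

\subsection{Adding points to a configuration}
Let $\rho:X_{r+1}\to X_r$ be the map which forgets the last point.

\begin{theorem}\label{lifting}
Let $T$ be an admissible space with a map to $X_r$, and let $\pi:T'\to T$ be the pullback of $\rho$. Let $f:Y\to T'$ be a map from an admissible space such that $\Lambda(Y)$ is a free module over $\Lambda(X_{r+1})$. Then
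\[ \pi_*:K^s(Y;f^*\cU_{T'})\longrightarrow K^s(Y;f^*\pi^*\cU_T) \]
is bijective for $s\leq r-3$ and injective for $s=r-2$.
\end{theorem}
\begin{proof}
Since $\pi$ has a section, the map $\cU_{T'}\to\pi^*\cU_T$ is surjective on homology, and its fibre $\mathcal I$ is pure. We have to show that $K^s(Y;f^*\mathcal I)=0$ for $s\leq r-2$. Write $A=\{1,\dots,r\}$, and use the labels $x$ and $x'$ for the points $r+1$ and $r+2$.

\emph{Step 1: reduction to a product of spheres.} For $\tau\in T'$ let $W_\tau$ be the fibre of $\pi$ through $\tau$; it is the complement of $r$ points in $\R^n$. For a local system $\cL$ on $T'\times_TT'$ we define a local system on $T'$ by taking relative chains:
\[ J(\cL)_\tau=C_*\bigl(W_\tau,\tau;\cL(-,\tau)\bigr)[-1]. \]
This is a version of the Long--Moody construction \cite{Lon}. As $W_\tau$ is homotopy equivalent to a wedge of $r$ spheres, the stalk is a sum of $r$ copies of $\cL(\tau,\tau)[n-2]$, naturally in $\cL$. So $J$ preserves purity, and it preserves fibre sequences which are short exact on homology.

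Let $\cP(\sigma,\tau)$ be the chains on the space of paths in $T'$ from $\sigma$ to $\tau$. The space of all paths from $W_\tau$ to $\tau$ projects to $\Omega_{\pi(\tau)}T$ by a homotopy equivalence. Hence $\mathcal I\simeq J(\cP)$.

Let $g:T'\to X_{r+1}\to S^A$ be given by the Gauss maps to $x$, and let $\cN(\sigma,\tau)$ be the chains on the space of paths from $g(\sigma)$ to $g(\tau)$. Sending a path $\beta$ to $(\beta,g\beta)$ defines a map $\cP\to\cP\otimes\cN$, which is split by the augmentation of $\cN$. Thus $\mathcal I$ is a retract of $J(\cP\otimes\cN)$. The latter is filtered by the $J(F^w\cP\otimes\cN)$. This filtration is finite in each weight, and its layers are sums of copies of $J(\cN)$ with shifted weights. It is therefore enough to treat $J(\cN)$ in place of $\mathcal I$.

Now $J(\cN)$ is pulled back from $X_{r+1}$. By the freeness assumption, its first page on $Y$ is a sum of copies of its first page on $X_{r+1}$, shifted upwards in $s$. So it remains to prove that
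\begin{equation}\label{goal}
K^s(X_{r+1};J(\cN))=0\quad\text{for } s\leq r-2.
\end{equation}

\emph{Step 2: duality.} The manifold $W_\tau$ has $r+1$ ends. They are represented by small spheres $S_a$ around the points $a\in A$ and by a large sphere $S_\infty$. Poincar\'e--Lefschetz duality identifies the chains of $(W_\tau,\tau)$ with the cochains of $W_\tau\setminus\{\tau\}$ relative to these spheres, shifted by $n$.

As $\tau$ varies, the spaces $W_\tau\setminus\{\tau\}$ form the bundle $q:X_{r+2}\to X_{r+1}$, and the spheres form trivial subbundles $q_a:X_{r+1}\times S_a\to X_{r+1}$. Fibrewise duality gives a fibre sequence
\begin{equation}\label{duality}
J(\cN)\longrightarrow q_*\cN[n-1]\longrightarrow \bigoplus_{a\in A\cup\{\infty\}}q_{a*}\cN[n-1].
\end{equation}
The sphere $S_a$ acts on $Q_A$ by left multiplication with $v_a$, where $v_\infty=\sum_{a\in A}v_a$. These maps are injective, so Proposition~\ref{fibre} applies to $q$ and to each $q_a$. Moreover, the $r+1$ spheres form a basis of $H_{n-1}(W_\tau\setminus\{\tau\})$. On homology, the second map of \eqref{duality} is therefore the projection
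\[ Q_A^{\,r+1}/Q_A\longrightarrow\bigoplus_a Q_A/v_aQ_A. \]
It is surjective, so \eqref{duality} is short exact on homology. We get exact sequences
\[ \bigoplus_a K^s(X_{r+1}\times S_a;\cN)\longrightarrow K^s(X_{r+1};J(\cN))\longrightarrow K^{s+1}(X_{r+2};\cN). \]

\emph{Step 3: vanishing.} Let $s\leq r-2$. The right hand term is zero by Proposition~\ref{forest}. For the left hand term, let $\eta$ denote the fundamental class of $S_a$. If $a\in A$, then \eqref{aomoto} becomes
\[ \sum_{b\neq a}\bigl(\omega_{ba}\otimes L_b-\omega_{bx}\otimes R_b\bigr)+\bigl(\eta\otimes L_a-\omega_{ax}\otimes R_a\bigr). \]
Filtering by the degree in $v_a$ removes the last bracket. What remains is a sum of upward shifts of the complex of Proposition~\ref{forest} for the set $A\setminus\{a\}$ and $P=\{x,a\}$. It is exact for $s<r-1$. If $a=\infty$, then \eqref{aomoto} becomes
\[ \sum_{b\in A}\bigl(\eta\otimes L_b-\omega_{bx}\otimes R_b\bigr). \]
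We filter by the multiples of $\eta$ and apply Proposition~\ref{forest} with $P=\{x\}$. This proves \eqref{goal}.
\end{proof}

\begin{corollary}\label{unique}
Let $q:W\to X_r$ be either a fibre power of $\rho$ or the projection $X_{r+2}\to X_r$. Let $f:Y\to W$ be the identity or, in the first case, the diagonal $X_{r+1}\to W$. Let $G$ be a group of permutations of the added points. Then
\[ q_*:H^D_G(Y;f^*\cU_W)_{\leq j}\longrightarrow H^D_G(Y;f^*q^*\cU_{X_r})_{\leq j} \]
is bijective whenever $D+(n-2)j\leq r-3$.
\end{corollary}
\begin{proof}
Forget the added points one at a time. Theorem~\ref{lifting} applies to each step (with $r+1$ in place of $r$ for the step $X_{r+2}\to X_{r+1}$). The freeness assumption holds by the Leray--Hirsch theorem. Hence $q_*$ is bijective on $K^s$ for $s\leq r-3$ and injective for $s=r-2$. The individual steps are not equivariant, but their composite is, and Proposition~\ref{comparison} applies to it.
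\end{proof}

\section{Formality of configuration spaces}
Unless stated otherwise, $k$ is now a field of characteristic $p>0$, and $r_0=(p-1)(n-2)+3$.

\subsection{Few points}
We need the following consequence of \cite{BH}, Theorem~E: for every $u\in\F_p^\times$, the $p$-completion of $X_r$ has a self-equivalence which acts as $u^s$ on the mod $p$ homology in degree $s(n-1)$. We combine it with the weight argument of G.~Drummond-Cole and G.~Horel \cite{DH}; no new idea is involved in this step.

\begin{theorem}\label{few}
For every $r$ there is a minimal model of $C_*(\Omega X_r)$ with $m_{(j)}=0$ for $0<j<p-1$. In particular, $X_r$ is formal for $r<r_0$.
\end{theorem}
\begin{proof}
We may assume that $k=\F_p$. Let $u$ be a generator of $\F_p^\times$. Completion does not change the mod $p$ chains on the loop space, so a minimal model has an $A_\infty$-automorphism $\varphi$ whose linear part $\varphi_1$ multiplies $U_w$ by $u^w$. For degree reasons, its higher components $\varphi_{(j)}$ have $1+(n-2)j$ arguments and raise the weight by $j$.

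Let $0<j<p-1$, and suppose that $m_{(i)}=0$ and $\varphi_{(i)}=0$ for $0<i<j$. Transport the structure along an isomorphism whose linear part is the identity and whose only higher component is $f_{(j)}$. This replaces $\varphi_{(j)}$ by
\[ \varphi_{(j)}+(1-u^j)\,f_{(j)}\circ(\varphi_1\otimes\dots\otimes\varphi_1). \]
Since $u^j\neq 1$, we can arrange that $\varphi_{(j)}=0$. The equation expressing that $\varphi$ is a morphism then gives $(u^j-1)m_{(j)}=0$, which completes the induction. The last claim follows from Proposition~\ref{criterion}.
\end{proof}

For $r=r_0$ one obstruction is left. In even dimensions the rotations of $\R^n$ dispose of it.

\begin{theorem}\label{critical}
Let $n$ be even. Then $X_{r_0}$ is formal over $k$, and $X_{n+1}$ is formal over $\Z$.
\end{theorem}
\begin{proof}
Let $r=r_0$, or let $r=n+1$ and $k=\Z$. In both cases there is a minimal model with $m_l=0$ for $2<l<r-1$, by Theorem~\ref{few} and for degree reasons, respectively. By \S\ref{obstruction} it suffices to show that the class $\gamma\in\HH^{r-1,*}(U)$ of $m_{r-1}$ is zero.

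The group $\Gamma=SU(n/2)$ acts on $X_r$. Applying a loop in $\Gamma$ to a configuration yields a map from the constant local system $C_*(\Omega\Gamma)$ to $\cU_{X_r}$, and hence a map
\[ H_{n-2}(\Omega\Gamma)\longrightarrow H^{2-n}(X_r;\cU_{X_r}). \]
In the fibration $\Omega SU(n/2-1)\to\Omega\Gamma\to\Omega S$, base and fibre have homology in even degrees only. So some class in $H_{n-2}(\Omega\Gamma)$ maps to the generator of $H_{n-2}(\Omega S)$. An orbit map $\Gamma\to X_r$ followed by any Gauss map is an orbit map $\Gamma\to S$. Therefore the resulting class in $H^{2-n}(X_r;\cU_{X_r})$ restricts to $z=z_r$ at a point.

By \eqref{hh}, the minimal model thus has a Hochschild cocycle $c_0+c_1+c_2+\cdots$, where $c_l$ has $l$ arguments and $c_0=z$. The part of the cocycle equation with $r-2$ arguments is
\[ [m_2,c_{r-3}]+[m_{r-1},z]=0. \]
Hence the Gerstenhaber bracket $[\gamma,z]$ vanishes in $\HH^{r-2,*}(U)$.

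The algebra $U$ is the enveloping algebra of the Lie algebra with the presentation of \S\ref{confs}. Killing all generators but $t_{12}$ maps the central element $z$ to $t_{12}$, so $z$ spans a direct factor of this Lie algebra. Thus $U=k[z]\otimes U'$ as quadratic algebras, and the Koszul resolution of $U'$ has length $r-2$. By the K\"unneth formula,
\[ \gamma=\frac{\partial}{\partial z}\cup\xi\qquad\text{for some}\quad \xi\in k[z]\otimes\HH^{r-2,*}(U'). \]
We have $[\xi,z]=0$, so the Leibniz rule gives $0=[\gamma,z]=\pm\xi$. Hence $\gamma=0$.
\end{proof}

\subsection{Many points}
Let the cyclic group $C_p$ permute the factors of $S^p$, and let $\Delta:S\to S^p$ be the diagonal. Classes on spaces with trivial action are regarded as equivariant by inflation. The next proposition says that $\eps_S$ has no symmetric extension to $S^p$.

\begin{proposition}\label{steenrod}
There is no class $\mu\in H^1_{C_p}(S^p;\cU_{S^p})_{\leq p-1}$ such that
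\[ \Delta^*\mu=\Delta_*\eps_S\quad\text{in}\quad H^1_{C_p}(S;\Delta^*\cU_{S^p})_{\leq p-1}. \]
\end{proposition}
\begin{proof}
Let $\omega$ be the fundamental class of $S$, and let $LS$ be the free loop space. Pull $\omega$ back along the evaluation $S^1\times LS\to S$ and integrate over $S^1$ to obtain $h\in H^{n-2}(LS)$. We view $h$ as a map of local systems $\cU_S\to k[n-2]$. It is bijective in weight one, so $h_*\eps_S=\pm\omega$.

All Steenrod operations of positive degree vanish on $\omega$, and hence on $h$. Let $P(h)\in H^{p(n-2)}_{C_p}((LS)^p)$ be the external $p$-th power. Steenrod's formula for its restriction to the diagonal (\cite{SE}, Chapter~VII) has only one non-zero term, the one belonging to the identity operation:
\begin{equation}\label{power}
\Delta^*P(h)=\theta\times h,\qquad 0\neq\theta\in H^{(p-1)(n-2)}(C_p;k).
\end{equation}

Since $(LS)^p=L(S^p)$, we can view $P(h)$ as an equivariant map $\cU_{S^p}\to k[p(n-2)]$. The target is pure of weight $p$, so truncation at excess $p-1$ removes exactly the part with $s=0$. What remains is the reduced complex $\tilde C^*=C^*/k$, shifted by $p(n-2)$. A class $\mu$ as in the statement would thus give
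\[ \nu\in H^N\bigl(C_p;\tilde C^*(S^p)\bigr),\qquad N=p(n-2)+1, \]
and by \eqref{power} we would have $\Delta^*\nu=\pm\theta\times\omega\neq 0$.

On the other hand, $C^*(S^p)$ is equivariantly quasi-isomorphic to $H^*(S)^{\otimes p}$. Hence $\tilde C^*(S^p)$ is a sum of shifted free $kC_p$-modules and one trivial module in degree $p(n-1)$. As $N<p(n-1)$, the class $\nu$ is a transfer from the trivial group, and so is $\Delta^*\nu$. But the transfer vanishes for $\tilde C^*(S)$, which is a shifted trivial module. This is a contradiction.
\end{proof}

\begin{theorem}\label{many}
If $r>r_0$, then $X_r$ is not formal over $k$.
\end{theorem}
\begin{proof}
Suppose that $X_r$ is formal, and let $\kappa$ be a class as in Proposition~\ref{classes}.(i). Let $q:W\to X_r$ be the $p$-fold fibre power of $\rho$, with diagonal $\Delta:X_{r+1}\to W$. The assumption on $r$ says precisely that
\[ 1+(n-2)(p-1)\leq r-3, \]
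so Corollary~\ref{unique} applies with $D=1$ and $j\leq p-1$. It provides classes
\[ \kappa'\in H^1(X_{r+1};\cU_{X_{r+1}})_{\leq p-1},\qquad \mu'\in H^1_{C_p}(W;\cU_W)_{\leq p-1} \]
with $\rho_*\kappa'=\rho^*\kappa$ and $q_*\mu'=q^*\kappa$. By \eqref{natural} and the case $j=0$ of the corollary, the leading term of $\kappa'$ is $\eps_{X_{r+1}}$. Furthermore, $q_*$ sends both $\Delta^*\mu'$ and $\Delta_*\kappa'$ to $\rho^*\kappa$. The corollary for $f=\Delta$ therefore gives
\begin{equation}\label{forced}
\Delta^*\mu'=\Delta_*\kappa'.
\end{equation}

Fix a configuration in $X_r$, and let $i:S\to X_{r+1}$ move the added point on a small sphere around the first point. The corresponding Gauss map $g$ satisfies $gi=\mathrm{id}$. Doing this for each added point, we get equivariant maps $i^p:S^p\to W$ and $g^p:W\to S^p$ which commute with the diagonals and satisfy $g^pi^p=\mathrm{id}$. The class $g_*i^*\kappa'$ has leading term $\eps_S$, so it equals $\eps_S$. By \eqref{forced}, the class $\mu=(g^p)_*(i^p)^*\mu'$ satisfies $\Delta^*\mu=\Delta_*\eps_S$. This contradicts Proposition~\ref{steenrod}.
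\end{proof}

\subsection{Odd dimensions in characteristic two}
Let $n$ be odd and $p=2$. The element $z_r$ is still central, but the proof of Theorem~\ref{critical} no longer produces a Hochschild class with this leading term. We show that there is none, again by rigidity and symmetry. Let $C_2$ act antipodally on $S$, and write $H_*(\Omega S)=k[t]$.

\begin{proposition}\label{projective}
No class in $H^{2-n}_{C_2}(S;\cU_S)_{\leq 2}$ has leading term $t$.
\end{proposition}
\begin{proof}
The constant loops split off weight zero, so there is an equivariant projection $\cU_S\to\cM=F^1\cU_S/F^3\cU_S$. Truncation at excess $2$ has no effect on $\cM$. A class with leading term $t$ would therefore give a class in $H^{2-n}(\R P^{n-1};\cM)$ lifting the section $t$ of $F^1/F^2$. The obstruction to such a lift is the class of the extension $\cM$, which lies in $H^{n-1}(\R P^{n-1};k)$.

Since $H_*(\Omega S;\Z)=\Z[t]$ is free, we may compute this class integrally and then reduce it. The antipodal map has degree $-1$, so it acts by $-1$ on $t$ and trivially on $t^2$. Thus the integral class lies in $H^{n-1}(\R P^{n-1};\Z^{\mathrm{or}})\cong\Z$, where $\Z^{\mathrm{or}}$ is the orientation system. Pullback to $H^{n-1}(S;\Z)$ is multiplication by $\pm2$. On $S$, the extension class is given by the adjoint action, and $[t,t]=2t^2$ because $t$ has odd degree. So the class on $\R P^{n-1}$ is a generator, and its reduction is non-zero.
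\end{proof}

\begin{theorem}\label{oddtwo}
If $n$ is odd, $p=2$ and $r\geq n+1$, then $X_r$ is not formal over $k$.
\end{theorem}
\begin{proof}
Otherwise, Proposition~\ref{classes}.(ii) gives a class $\zeta\in H^{2-n}(X_r;\cU_{X_r})$ with leading term $z_r$. Let $C_2$ exchange the last two points of $X_{r+2}$. We have
\[ (2-n)+2(n-2)=n-2\leq r-3, \]
so by Corollary~\ref{unique} the class $\zeta$ lifts to
\[ \mu\in H^{2-n}_{C_2}(X_{r+2};\cU_{X_{r+2}})_{\leq 2}. \]
The central element $z_{r+2}$ maps to $z_r$. By the case $j=1$ of the corollary, it is the leading term of $\mu$.

Let $i:S\to X_{r+2}$ keep the first $r$ points fixed and place the last two at opposite points of a small sphere away from them. Let $g$ be the Gauss map of the last two points. Both maps are equivariant, and we can arrange that $gi=\mathrm{id}$. Then $g_*i^*\mu$ has leading term $g_*z_{r+2}=t$, contradicting Proposition~\ref{projective}.
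\end{proof}

\begin{proof}[Proof of Theorem~\ref{integral}]
The homology of $X_r$ is free of finite rank, so formality over $\Z$ implies formality over $\F_2$. For $n=2$ the remaining implications are contained in Theorem~\ref{salvatore}. For $n\geq 3$, Theorems~\ref{many} and~\ref{oddtwo} show that (ii) implies (iii). Finally, (iii) implies (i) by Theorem~\ref{salvatore}.(i) and Theorem~\ref{critical}.
\end{proof}

\begin{remark}
Suppose that $n$ and $p$ are odd and $r=r_0$. After Theorem~\ref{few}, the only obstruction left is $\gamma_{p-1}\in\HH^{r-1,*}(U)$. The element $z_r$ is not central in this case, so neither the proof of Theorem~\ref{critical} nor that of Theorem~\ref{oddtwo} applies. We do not know whether this class vanishes.
\end{remark}

\end{document}
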